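\documentclass{article}
\usepackage[textwidth=135mm,textheight=200mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\h}{{\sf h}}
\newcommand{\hr}{{\sf r}}
\newcommand{\Q}{{\sf Q}}
\newcommand{\RCD}{{\sf RCD}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\prob}[1]{\mathscr P(#1)}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\En}{\mathcal E}

\title{H\"older stability of optimal transport maps\\ on $\RCD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
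\maketitle

\begin{abstract}
We show that on $\RCD(K,N)$ spaces optimal transport maps depend H\"older continuously on the target measure, and that the exponent must degenerate as $N\to\infty$. The estimate is new even as a uniform bound on smooth manifolds with Ricci curvature bounded below. It is obtained by approximating two almost minimizing curves by entropic interpolations that share a Schr\"odinger potential.
\end{abstract}

\tableofcontents

\section{Main result and comments}

The subject of this paper is the dependence of optimal transport maps on their data, when all that is known about the ambient space is a lower bound on the Ricci curvature and an upper bound on the dimension. Throughout, $(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space with $K\in\R$, $N\in(1,\infty)$ and $\mm$ of full support (see \cite{AGS14,Gigli15,EKS}). Such a space is proper and geodesic. Geodesics are minimizing, have constant speed and are defined on $[0,1]$.

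Fix a closed ball $B\subset\X$ of radius $R>0$, put $\mm_B:=\mm(B)^{-1}\mm|_B$, and consider the cost $c:=\sfd^p/p$ with $p\in(1,\infty)$. If $\rho,\mu\in\prob B$ and $\rho\ll\mm$, there is a unique optimal plan from $\rho$ to $\mu$, and it is induced by a map $T_\mu$. See \cite{GRS} for $p=2$ and \cite{CH,Deng} in general; this will also follow from Theorem \ref{thm:point} below. The problem is to estimate the distance between $T_\mu$ and $T_\nu$ in terms of that between $\mu$ and $\nu$.

In $\R^d$ with $p=2$, H\"older estimates go back to Berman \cite{Berman} and Delalande--M\'erigot \cite{DM}. For sources with bounded density the sharp form is $\|T_\mu-T_\nu\|_{L^2(\rho)}\leq CW_1(\mu,\nu)^{1/4}$, see \cite{Merigot,Letrouit,Ford}. Other powers $p$ are treated in \cite{MT}. Kitagawa, Letrouit and M\'erigot \cite{KLM} proved H\"older stability of potentials and of maps on a given Riemannian manifold, and conjectured that such results persist on metric measure spaces with synthetic curvature bounds (see \cite[\S1.2]{KLM} and \cite[\S1.1]{HZ1}). The best results in this direction are due to Han and Zhu:

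\begin{Theorem}[\cite{HZ1,HZ2}]\label{thm:HZ}
Let $p=2$ and let $\rho\in\prob B$ be concentrated on a John domain $S$, on which its density lies between two positive constants. Then there is $C>0$ such that for all $\mu,\nu\in\prob B$ the Kantorovich potentials, normalized to have zero $\rho$-mean, satisfy
\[
\|\varphi_\mu-\varphi_\nu\|_{L^2(\rho)}\leq C\,W_1(\mu,\nu)^{1/2}.
\]
If moreover $\X$ is an Alexandrov space with its Hausdorff measure and $S$ has finite perimeter, then $\int\sfd^2(T_\mu,T_\nu)\,\d\rho\leq C\,W_1(\mu,\nu)^{1/6}$.
\end{Theorem}

Thus Ricci bounds are known to control the potentials, while the estimates for the maps require a bound on the sectional curvature. Our main result removes this requirement. Put
\[
q:=\min\{1,2/p\},\qquad\qquad\theta:=\frac{q}{100N}.
\]
From now on, unless otherwise stated, $C$ denotes a positive constant depending only on $K,N,p,R$, which may change from line to line.

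\begin{Theorem}\label{thm:main}
Let $\rho\in\prob B$ satisfy $\rho\leq\Lambda\mm_B$. Then for every $\mu,\nu\in\prob B$ we have
\begin{equation}\label{eq:main}
\int\sfd(T_\mu,T_\nu)\,\d\rho\leq C\Lambda\,W_1(\mu,\nu)^{\theta}.
\end{equation}
\end{Theorem}

We give two further versions of this result. In the first, both marginals vary and the competing plan need not be optimal. Let $\mathcal C(\cdot,\cdot)$ be the optimal cost and equip $B\times B$ with the sum of the distances on the factors.

\begin{Theorem}\label{thm:plans}
Let $\rho,\mu\in\prob B$ with $\rho\leq\Lambda\mm_B$. Let $\pi\in\prob{B\times B}$ be arbitrary, with marginals $\rho',\mu'$, and put $e(\pi):=\int c\,\d\pi-\mathcal C(\rho',\mu')$. Then
\[
W_1\big(\pi,(\Id,T_\mu)_*\rho\big)\leq C\Lambda\big(W_1(\rho,\rho')+W_1(\mu,\mu')+e(\pi)\big)^\theta.
\]
\end{Theorem}

The second version is pointwise, and the proof is organized around it. For $\psi\in C(B)$ and $x,y\in B$ define the $c$-transform and the duality gap by
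\[
\varphi(x):=\min_{y\in B}\{c(x,y)-\psi(y)\},\qquad G(x,y):=c(x,y)-\varphi(x)-\psi(y)\geq0 .
\]

\begin{Theorem}\label{thm:point}
For every $\psi\in C(B)$ there is a Borel function $g:B\to[1,\infty]$ such that $\mm_B(\{g>\lambda\})\leq C/\lambda$ for all $\lambda>0$, and such that the following holds whenever $g(x)<\infty$. The function $G(x,\cdot)$ has exactly one zero $T(x)$, and for every $y\in B$
\begin{equation}\label{eq:end}
\sfd(y,T(x))\leq g(x)\,G(x,y)^{\frac q{80N+2}} .
\end{equation}
Moreover, if $\gamma,\gamma'$ are geodesics from $x$ to $T(x)$ and from $x$ to $y$, then
\begin{equation}\label{eq:mid}
\sfd(\gamma_t,\gamma'_t)\leq\Big(\frac{g(x)}{1-t}\Big)^{40N}G(x,y)^{q/2}\qquad\text{for all }t\in[0,1).
\end{equation}
\end{Theorem}

Let us derive Theorems \ref{thm:main} and \ref{thm:plans} from it. The reduction to the duality gap is the one used in the Euclidean case in \cite{Merigot,Ford}. Let $(\varphi,\psi)$ be a $c$-conjugate optimal pair for $(\rho,\mu)$ on $B$, see \cite[Theorem 5.10]{Villani}. Both functions are Lipschitz with constant $L:=(2R)^{p-1}$. Optimal plans are concentrated on $\{G=0\}$, so $T_\mu=T$ $\rho$-a.e.

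Put $\beta:=(80N+2)/(100N)$ and note that $\beta/(1-\theta)\leq5/6$. Since distances in $B$ are at most $2R$, \eqref{eq:end} gives $\sfd(y,T(x))\leq Cg(x)^\beta G(x,y)^\theta$. Also $\int g^{5/6}\,\d\mm_B\leq C$ and $\Lambda\geq1$. By H\"older's inequality, every $\sigma\in\prob{B\times B}$ with first marginal $\rho$ satisfies
\begin{equation}\label{eq:coer}
\int\sfd(y,T_\mu(x))\,\d\sigma(x,y)\leq C\Lambda\Big(\int G\,\d\sigma\Big)^\theta.
\end{equation}
The functional $\mathcal C$ is $L$-Lipschitz for $W_1$ in each variable, and $\mathcal C(\rho,\mu)=\int\varphi\,\d\rho+\int\psi\,\d\mu$. Hence for $\pi$ as in Theorem \ref{thm:plans}
\begin{equation}\label{eq:gap}
\int G\,\d\pi\leq e(\pi)+2L\big(W_1(\rho,\rho')+W_1(\mu,\mu')\big).
\end{equation}
Taking $\sigma=\pi=(\Id,T_\nu)_*\rho$ gives Theorem \ref{thm:main}. For Theorem \ref{thm:plans}, take random points $x,x',y$ such that $(x,x')$ is a $W_1$-optimal coupling of $\rho,\rho'$ and $(x',y)$ has law $\pi$, and let $\sigma$ be the law of $(x,y)$. Then $\int G\,\d\sigma\leq\int G\,\d\pi+2LW_1(\rho,\rho')$. The conclusion follows from \eqref{eq:coer} and \eqref{eq:gap} by coupling $(x',y)$ with $(x,T_\mu(x))$.

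\bigskip

All the exponents in the earlier results recalled above are independent of the dimension. Under Ricci bounds this is impossible for maps:

\begin{Theorem}\label{thm:ex}
Let $p=2$ and $N\geq5$. There are an $\RCD(0,N)$ space, a probability measure $\rho$ whose density lies between two positive constants on a compact Lipschitz domain and vanishes elsewhere, a constant $c_0>0$, and probability measures $\mu_n\neq\nu_n$ supported in a fixed compact set, such that $W_\infty(\mu_n,\nu_n)\to0$ and
\[
\int\sfd(T_{\mu_n},T_{\nu_n})\,\d\rho\geq c_0\,W_\infty(\mu_n,\nu_n)^{\frac1{1+\sqrt{N-1}}}.
\]
\end{Theorem}

Some comments on these statements are in order.
\begin{itemize}
\item[-] The source is only required to have bounded density. No lower bound on the density and no regularity or connectedness of the support is needed, and the targets are arbitrary. On a complete $N$-dimensional manifold with ${\rm Ric}\geq K$, the constant in \eqref{eq:main} does not depend on the sectional curvature, the injectivity radius or the volume.
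\item[-] For $p=2$ and $N\geq 5$, the best exponent in \eqref{eq:main} lies between $1/(100N)$ and $1/(1+\sqrt{N-1})$. We do not determine it. The upper bound already shows that the Euclidean $L^2$ estimate with exponent $1/4$ fails for $N>10$. On a fixed manifold or Alexandrov space, and for the sources considered there, \cite{KLM,HZ1} give better exponents than ours.
\item[-] Away from the final time and from a set of small mass, the exponent does not depend on $N$. Let $T^t_\mu(x)$ be the point at time $t<1$ on the geodesic from $x$ to $T_\mu(x)$. By \eqref{eq:mid}, \eqref{eq:gap} and Markov's inequality, for every $\delta\in(0,1)$ we have
\begin{equation}\label{eq:interior}
\sfd(T^t_\mu,T^t_\nu)\leq C\Big(\frac{\Lambda}{\delta(1-t)}\Big)^{40N}\Big(\frac{W_1(\mu,\nu)}\delta\Big)^{q/2}
\end{equation}
outside a set of $\rho$-measure $\delta$. For $p=2$ the power $1/2$ of $W_1$ is optimal even in a Euclidean half-plane, as we shall see in Section \ref{se:ex}.
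\end{itemize}

We point out two consequences. The first is a regularity property of optimal maps. Since $G(x,T(x'))\leq2L\,\sfd(x,x')$, inequality \eqref{eq:end} shows that $T$ is H\"older continuous on $\{g\leq\lambda\}$, with exponent $q/(80N+2)$ and constant $C\lambda$. This set misses $\mm_B$-measure at most $C/\lambda$.

The second is a rate for entropic regularization. For $\eps\in(0,1/2)$ let $\pi^\eps$ minimize $\int c\,\d\pi+\eps H(\pi\,|\,\rho\otimes\mu)$ among the plans from $\rho$ to $\mu$, where $H$ is the relative entropy. By the Bishop--Gromov inequality, $B$ can be partitioned into at most $C\eps^{-N}$ Borel sets of diameter at most $\eps$. The corresponding block approximation \cite{CDPS} of the optimal plan has cost at most $\mathcal C(\rho,\mu)+2L\eps$ and entropy at most $\log(C\eps^{-N})$. Hence $e(\pi^\eps)\leq C\eps|\log\eps|$, and \eqref{eq:coer}, \eqref{eq:gap} give
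\[
\int\sfd(y,T_\mu(x))\,\d\pi^\eps(x,y)\leq C\Lambda\,(\eps|\log\eps|)^\theta .
\]

\section{Strategy and proof}

\subsection{Why an approximation is needed}

A lower bound on the sectional curvature turns closeness of the initial velocities of two geodesics into closeness of their endpoints. This is how one usually passes from potentials to maps, and the step is not available under Ricci bounds. We argue differently. For most $x$, the transport geodesic can be prolonged a little backwards from $x$ without losing optimality (Proposition \ref{pro:ext}). If $G(x,y)$ is small, we then get two almost minimizing curves, ending at $T(x)$ and at $y$, with a common initial piece. It remains to bound how fast such curves can separate.

Define the energy of an absolutely continuous curve $\gamma:[0,1]\to\X$ as $\En(\gamma):=\frac12\int_0^1|\dot\gamma_t|^2\,\d t$. Given $M>0$ and $\eta\geq0$, call $\gamma$ an {\bf $(M,\eta)$-geodesic} if
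\[
\En(\gamma)\leq M\qquad\text{and}\qquad\En(\gamma)\leq\tfrac12\sfd^2(\gamma_0,\gamma_1)+\eta .
\]

\begin{Proposition}[Quantitative non-branching]\label{pro:qnb}
Let $\gamma^1,\gamma^2$ be $(M,\eta)$-geodesics with $\gamma^1_0=\gamma^2_0$ and $\gamma^1_\delta=\gamma^2_\delta$ for some $\delta\in(0,1)$. Then
\[
\sfd(\gamma^1_t,\gamma^2_t)\leq\frac{C(K,N,M)\,\sqrt\eta}{(\delta(1-t))^{40N}}\qquad\text{for all }t\in[\delta,1).
\]
\end{Proposition}

For $\eta=0$ this is the non-branching theorem of Deng \cite{Deng}, proved by extending the methods of Colding--Naber \cite{CN}. We need the polynomial dependence on both $\eta$ and $\delta$, and our proof does not use these results.

Ricci bounds give information on diffuse measures rather than on single curves, so the curves have to be regularized. Here we borrow the central idea of Gigli and Tamanini \cite{GT18,GT21}: replace a geodesic by an entropic interpolation with viscosity $\eps$, and use a dimensional bound on a Laplacian to get estimates uniform in $\eps$. They send $\eps$ to $0$ in order to differentiate twice along the geodesic. We instead tune $\eps$ to the squared distance between $\gamma^1$ and $\gamma^2$, and we exploit the Markov property. On a short time interval, the heat kernels centred along each curve are close to an entropic interpolation, and the two interpolations have the same transition kernel. Therefore heat kernels that overlap at the beginning of the interval still overlap at its end.

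Two further ingredients have precedents. The use of the heat flow to control the excess function near a geodesic comes from \cite{CN}. The use of the overlap of two measures to exclude branching is in the spirit of Rajala--Sturm \cite{RS}.

\subsection{Entropic interpolation: setting and tools}

Put $k:=\max\{-K,0\}$. Let $\h_t$ be the heat flow with generator $\Delta$ and let $\h_t\delta_x=\hr_t(x,\cdot)\mm\in\prob\X$ be its kernel, so that $\h_tF(x)=\int F\,\d\h_t\delta_x$ for bounded Borel $F$. We use the following known inequalities, valid for all $t>0$, $x,y\in\X$ and bounded Borel $F$:
\begin{subequations}
\begin{align}
W_2(\h_t\delta_x,\h_t\delta_y)&\leq e^{kt}\sfd(x,y),\label{eq:contr}\\
\Lip(\h_tF)&\leq\frac{e^{kt}}{\sqrt{2t}}\sup|F|,\label{eq:lip}\\
\h_t(F^2)-(\h_tF)^2&\leq2te^{2kt}\,\Lip(F)^2,\label{eq:poinc}\\
\h_tF(y)&\leq\log\h_t(e^F)(x)+e^{2kt}\,\frac{\sfd^2(x,y)}{4t}.\label{eq:logh}
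\end{align}
\end{subequations}
The first two are in \cite{AGS14,AGMR}. The last two are the local Poincar\'e inequality and Wang's log-Harnack inequality \cite{Wang}; see \cite{AGS15} for $\RCD$ spaces. Apply \eqref{eq:logh} at time $\tau/2$, integrate it against an optimal coupling of $\h_{\tau/2}\delta_x$ and $\h_{\tau/2}\delta_y$, and use \eqref{eq:contr}. This gives
\begin{equation}\label{eq:logh2}
\h_\tau F(y)\leq\h_{\tau/2}\big(\log\h_{\tau/2}(e^F)\big)(x)+e^{2k\tau}\,\frac{\sfd^2(x,y)}{2\tau}.
\end{equation}
The dimension enters through Gigli's Laplacian comparison \cite{Gigli15}. With $\sfd_z:=\sfd(z,\cdot)$, it implies
\begin{equation}\label{eq:lap}
\Delta\frac{\sfd_z^2}2\leq N+\sqrt{kN}\,\sfd_z\leq\frac{3N}2+\frac k2\sfd_z^2
\end{equation}
in the weak sense, that is, when tested against non-negative $W^{1,2}$ functions with compact support. We normalize the total variation distance between probability measures as $\|\mu-\nu\|:=\sup_{0\leq F\leq1}|\int F\,\d(\mu-\nu)|\in[0,1]$.

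Fix $M>0$ and a concave, non-decreasing $C^2$ function $\chi:[0,\infty)\to[0,\infty)$ which is the identity on $[0,M]$ and is constant on $[2M,\infty)$. Then $0\leq\chi'\leq1$, $\chi(r)\leq r$, and $\chi$ is subadditive. For $z\in\X$ and $t>0$ put
\[
u^z_t:=\chi\Big(\frac{\sfd_z^2}{2t}\Big),\qquad\qquad A(t):=\frac{3N}{2t}+2kM.
\]
Given $0<a<b<1$ and $\tau>0$, we choose the viscosity $\eps:=\tau/(b-a)$ and define the {\bf Schr\"odinger potentials} and the associated Markov operator by
\begin{equation}\label{eq:Q}
\psi^\eps_t:=\eps\log\h_{\eps(b-t)/2}\big(e^{u^z_b/\eps}\big),\quad t\in[a,b],\qquad\quad\Q F:=\frac{\h_{\tau/2}\big(Fe^{u^z_b/\eps}\big)}{\h_{\tau/2}\big(e^{u^z_b/\eps}\big)}.
\end{equation}
For $x\in\X$ put $f:=\hr_{\tau/2}(x,\cdot)\,e^{-\psi^\eps_a/\eps}$. The probability densities
\[
\h_{\eps(t-a)/2}f\cdot\h_{\eps(b-t)/2}\big(e^{u^z_b/\eps}\big),\qquad t\in[a,b],
\]
form an {\bf entropic interpolation} in the sense of \cite{Leonard,GT18}. It starts from $\h_{\tau/2}\delta_x$ and ends at the measure $(\h_{\tau/2}\delta_x)\Q$, which acts as $F\mapsto\h_{\tau/2}(\Q F)(x)$. The essential point is that $\Q$ does not depend on $x$. Kernels of the form \eqref{eq:Q} are also used in \cite{HZ1,HZ2}, there to prove concavity of a regularized dual functional.

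\subsection{Entropic interpolation: uniform control}

We first compare $\psi^\eps_a$ with its inviscid counterpart $u^z_a$.

\begin{Lemma}\label{le:pot}
For all $z\in\X$ and $s,t>0$, and with the notation above, we have everywhere on $\X$
\begin{equation}\label{eq:pot}
\h_su^z_t\leq u^z_t+sA(t),\qquad\qquad\psi^\eps_a\leq u^z_a+\tfrac\tau2A(a).
\end{equation}
\end{Lemma}

\begin{proof}
Write $u_t=u^z_t$ and $r=\sfd_z^2/(2t)$. Let $\zeta\in W^{1,2}\cap L^1(\X)$ be non-negative. The function $\chi'(r)\zeta$ has compact support and vanishes where $r\geq2M$. By \eqref{eq:lap} and $\chi''\leq0$,
\begin{equation}\label{eq:lapu}
\begin{split}
-\int\la\nabla u_t,\nabla\zeta\ra\,\d\mm&=-\int\la\nabla r,\nabla(\chi'(r)\zeta)\ra\,\d\mm+\int\chi''(r)|\nabla r|^2\zeta\,\d\mm\\
&\leq\int\Big(\frac{3N}{2t}+kr\Big)\chi'(r)\zeta\,\d\mm\leq A(t)\int\zeta\,\d\mm .
\end{split}
\end{equation}
Now $u_t$ is the sum of a constant and a compactly supported Lipschitz function, and the heat flow preserves mass. Thus $\frac{\d}{\d s}\int u_t\,\h_s\zeta\,\d\mm\leq A(t)\int\zeta\,\d\mm$. The first inequality follows $\mm$-a.e.\ from the symmetry of $\h_s$, and everywhere by continuity.

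For the second, note that $|\nabla r|^2\leq2r/t$, so that
\[
\partial_tu_t+\tfrac12|\nabla u_t|^2\leq\big(\chi'(r)^2-\chi'(r)\big)\frac rt\leq0\qquad\mm\text{-a.e.}
\]
Put $w_t:=e^{u_t/\eps}$ and $\zeta_t:=\h_{\eps(t-a)/2}\zeta$ for $t\in[a,b]$. Up to an additive constant, the functions $w_t$ are Lipschitz, are supported in a fixed compact set and are $C^1$ in $t$. Using \eqref{eq:lapu} with the test function $w_t\zeta_t$, for $t\in(a,b)$ we get
\[
\begin{split}
\frac\d{\d t}\int w_t\zeta_t\,\d\mm&=\frac1\eps\int\big(\partial_tu_t+\tfrac12|\nabla u_t|^2\big)w_t\zeta_t\,\d\mm-\frac12\int\la\nabla u_t,\nabla(w_t\zeta_t)\ra\,\d\mm\\
&\leq\frac{A(a)}2\int w_t\zeta_t\,\d\mm .
\end{split}
\]
By Gronwall's lemma, symmetry and continuity, $\h_{\tau/2}w_b\leq e^{(b-a)A(a)/2}w_a$ on $\X$. Taking $\eps\log$ of both sides concludes the proof.
\end{proof}

The next estimate is the core of the argument. It says that the entropic interpolation follows every almost geodesic issuing from $z$, with an error that stays bounded as $\eps\downarrow0$ provided $\eta\leq\tau$.

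\begin{Proposition}\label{pro:step}
Let $\gamma$ be an $(M,\eta)$-geodesic with $\gamma_0=z$. Let $0<a<b<1$ and $\tau>0$ with $2k\tau\leq1$, and let $\Q$ be as in \eqref{eq:Q}. Then
\[
\big\|\h_\tau\delta_{\gamma_b}-(\h_{\tau/2}\delta_{\gamma_a})\Q\big\|\leq\sqrt{\mathcal H/2},
\]
where
\begin{equation}\label{eq:H}
\mathcal H:=(b-a)\Big(\frac\eta\tau+\frac{3N}{2a}+\frac{3N}{2(1-b)}+8kM\Big).
\end{equation}
\end{Proposition}

\begin{proof}
Put $x:=\gamma_a$, $y:=\gamma_b$, $w:=\gamma_1$. Let $F:\X\to[0,1]$ be Borel, let $\lambda\in\R$, and set
\[
D:=\h_\tau F(y)-\h_{\tau/2}(\Q F)(x).
\]
Hoeffding's lemma, applied to the Markov kernel $\Q$, gives $\log\Q(e^{\lambda F})\leq\lambda\Q F+\lambda^2/8$. Hence
\[
\log\h_{\tau/2}\big(e^{u^z_b/\eps+\lambda F}\big)=\frac{\psi^\eps_a}\eps+\log\Q(e^{\lambda F})\leq\frac{\psi^\eps_a}\eps+\lambda\Q F+\frac{\lambda^2}8 .
\]
Apply \eqref{eq:logh2} to the function $u^z_b/\eps+\lambda F$. Since $\tau=\eps(b-a)$, we obtain
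\begin{equation}\label{eq:D}
\eps\Big(\lambda D-\frac{\lambda^2}8\Big)\leq\h_{\tau/2}\psi^\eps_a(x)+e^{2k\tau}\frac{\sfd^2(x,y)}{2(b-a)}-\h_\tau u^z_b(y).
\end{equation}
We bound the three terms on the right. The two inequalities in \eqref{eq:pot} give
\[
\h_{\tau/2}\psi^\eps_a(x)\leq\frac{\sfd^2(z,x)}{2a}+\tau A(a).
\]
Since $e^{2k\tau}\leq1+4k\tau$ and $\sfd^2(x,y)/(2(b-a))\leq\En(\gamma)\leq M$, the second term is at most
\[
\frac{\sfd^2(x,y)}{2(b-a)}+4k\tau M .
\]
For the third, start from the inequality $\frac12\sfd^2(z,w)\leq\frac{\sfd_z^2}{2b}+\frac{\sfd_w^2}{2(1-b)}$, valid on all of $\X$. Its left-hand side is at most $M$, so applying $\chi$ yields $\frac12\sfd^2(z,w)\leq u^z_b+u^w_{1-b}$. Integrating against $\h_\tau\delta_y$ and using \eqref{eq:pot} for $u^w_{1-b}$, we find
\[
-\h_\tau u^z_b(y)\leq\frac{\sfd^2(y,w)}{2(1-b)}+\tau A(1-b)-\frac{\sfd^2(z,w)}2 .
\]
Finally,
\[
\frac{\sfd^2(z,x)}{2a}+\frac{\sfd^2(x,y)}{2(b-a)}+\frac{\sfd^2(y,w)}{2(1-b)}\leq\En(\gamma)\leq\frac{\sfd^2(z,w)}2+\eta .
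\]
The right-hand side of \eqref{eq:D} is therefore at most $\eta+\tau\big(A(a)+A(1-b)+4kM\big)=\eps\mathcal H$. The choice $\lambda=4D$ gives $2D^2\leq\mathcal H$.
\end{proof}

Each application of Proposition \ref{pro:step} loses some overlap. The following lemma restores it, at the price of multiplying the scale by a universal factor.

\begin{Lemma}\label{le:restore}
Let $x,y\in\X$ and $\tau>0$ with $100k\tau\leq1/10$. If $\|\h_\tau\delta_x-\h_\tau\delta_y\|\leq3/4$, then $\|\h_{100\tau}\delta_x-\h_{100\tau}\delta_y\|\leq1/4$.
\end{Lemma}

\begin{proof}
Let $F:\X\to[0,1]$ be Borel and put $\tilde F:=\h_{99\tau}F$. Applying \eqref{eq:lip} to $F-\frac12$ gives $\Lip(\tilde F)\leq e^{99k\tau}/(2\sqrt{198\tau})$. By \eqref{eq:poinc}, the standard deviation of $\tilde F$ with respect to each of $\h_\tau\delta_x$, $\h_\tau\delta_y$ is at most $e^{1/10}/\sqrt{396}$. The corresponding means are $m_x:=\h_{100\tau}F(x)$ and $m_y:=\h_{100\tau}F(y)$. The minimum $\omega$ of these two measures has mass at least $1/4$, so
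\[
\tfrac12|m_x-m_y|\leq\|\tilde F-m_x\|_{L^2(\omega)}+\|\tilde F-m_y\|_{L^2(\omega)}\leq\frac{2e^{1/10}}{\sqrt{396}}<\frac18 .\qedhere
\]
\end{proof}

\subsection{Quantitative non-branching}

\begin{proof}[Proof of Proposition \ref{pro:qnb}]
We may assume $t>\delta$. We may also assume $\eta>0$, since the case $\eta=0$ follows by letting $\eta\downarrow0$. Put
\[
V(s,\tau):=\|\h_\tau\delta_{\gamma^1_s}-\h_\tau\delta_{\gamma^2_s}\| .
\]
The two curves have the same initial point, so Proposition \ref{pro:step} applies to both with the same $\Q$. A Markov operator does not increase the total variation distance. Hence, for $0<a<b<1$ and $2k\tau\leq1$,
\begin{equation}\label{eq:V}
V(b,\tau)\leq V(a,\tau/2)+\sqrt{2\mathcal H},
\end{equation}
with $\mathcal H$ as in \eqref{eq:H}.

\emph{Choice of times and scales.} Let $\Psi(s):=\frac{3N}2\log\frac s{1-s}+8kMs$. Choose $\delta=t_0<\dots<t_n=t$ such that
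\[
\Psi(t_{j+1})-\Psi(t_j)\leq\tfrac1{10},\qquad\qquad n\leq10\big(\Psi(t)-\Psi(\delta)\big)+1,
\]
and put $\tau_j:=200^j\eta$. Since $\log200<16/3$ and $\Psi(t)-\Psi(\delta)\leq\frac{3N}2\log\frac1{\delta(1-t)}+8kM$, we have
\[
\tau_n\leq C(K,M)\,\eta\,(\delta(1-t))^{-80N}.
\]
It is therefore enough to prove that
\begin{equation}\label{eq:claim}
\sfd^2(\gamma^1_t,\gamma^2_t)\leq80A(1)\tau_n .
\end{equation}
The left-hand side is at most $8M$, so we may assume $10A(1)\tau_n\leq M$. In particular $k\tau_n\leq1/20$.

\emph{Induction.} We claim that $V(t_j,\tau_j)\leq3/4$ for $j=0,\dots,n$. For $j=0$ the two measures coincide. Assume the claim for some $j<n$ and put $a=t_j$, $b=t_{j+1}$, $\tau=\tau_{j+1}$. Lemma \ref{le:restore} gives $V(a,\tau/2)\leq1/4$. Both $\log\frac ba$ and $\log\frac{1-a}{1-b}$ lie in $[0,1/15]$, whence
\[
\frac{b-a}a\leq e^{1/15}\log\frac ba,\qquad\qquad\frac{b-a}{1-b}\leq e^{1/15}\log\frac{1-a}{1-b}.
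\]
Consequently
\[
\mathcal H\leq\frac1{200}+e^{1/15}\big(\Psi(b)-\Psi(a)\big)\leq\frac1{200}+\frac{e^{1/15}}{10}<\frac18,
\]
and \eqref{eq:V} gives $V(b,\tau)\leq\frac14+\frac12$. The claim is proved.

\emph{From overlap to distance.} For every $y\in\X$, \eqref{eq:pot} gives $\h_{\tau_n}u^y_1(y)\leq A(1)\tau_n$. Outside the open ball with centre $y$ and radius $r:=\sqrt{20A(1)\tau_n}$ we have $u^y_1\geq\chi(10A(1)\tau_n)=10A(1)\tau_n$. Thus $\h_{\tau_n}\delta_y$ gives this ball mass at least $9/10$. If the balls of radius $r$ around $\gamma^1_t$ and $\gamma^2_t$ were disjoint, we would get $V(t,\tau_n)\geq4/5$, contrary to the claim. So they intersect, and \eqref{eq:claim} follows.
\end{proof}

\subsection{Backward extension and conclusion}

Fix $\psi\in C(B)$ and $\delta\in(0,1/2]$, and put
\[
\Phi(z,y):=(1-\delta)^{p-1}c(z,y)-\psi(y).
\]
For a non-empty compact set $Y\subset B$, let $E_\delta(Y)$ be the set of points $\gamma_\delta$, where $\gamma$ is a geodesic such that $\gamma_0\in B$, $\gamma_1\in Y$ and $\gamma_1$ minimizes $\Phi(\gamma_0,\cdot)$ over $Y$. This is a compact subset of the closed ball $B'$ concentric with $B$ and of radius $(1+2\delta)R$. Write $E_\delta:=E_\delta(B)$.

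The following statement is a measure estimate of Alexandrov--Bakelman--Pucci type. The argument through finite sets of targets is that of Cavalletti--Huesmann \cite{CH}.

\begin{Proposition}\label{pro:ext}
We have $\mm_B(B\setminus E_\delta)\leq C\delta$.
\end{Proposition}

\begin{proof}
Let first $Y=\{y_1,\dots,y_n\}$ be finite. Let $P_i$ be the compact set of $z\in B$ for which $y_i$ minimizes $\Phi(z,\cdot)$ over $Y$. Let $Z_i$ be the compact set of points $\gamma_\delta$, with $\gamma$ a geodesic from a point of $P_i$ to $y_i$. The measure contraction property \cite{Sturm,Rajala} gives
\[
\mm(Z_i)\geq(1-\delta)^Ne^{-2R\delta\sqrt{kN}}\,\mm(P_i)\geq(1-C\delta)\,\mm(P_i).
\]
We claim that the $Z_i$ are disjoint. Suppose that geodesics $\gamma^i$ from $z_i\in P_i$ to $y_i$ and $\gamma^j$ from $z_j\in P_j$ to $y_j$, of lengths $\ell_i,\ell_j$, meet at time $\delta$. Minimality, the triangle inequality and convexity give
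\[
\begin{split}
\ell_i^p+\ell_j^p&\leq\sfd^p(z_i,y_j)+\sfd^p(z_j,y_i)\\
&\leq\big(\delta\ell_i+(1-\delta)\ell_j\big)^p+\big(\delta\ell_j+(1-\delta)\ell_i\big)^p\leq\ell_i^p+\ell_j^p .
\end{split}
\]
Equality holds throughout, so $\ell_i=\ell_j=\sfd(z_i,y_j)$ by strict convexity. The curve equal to $\gamma^i$ on $[0,\delta]$ and to $\gamma^j$ on $[\delta,1]$ is then a geodesic. Proposition \ref{pro:qnb} with $\eta=0$ shows that it coincides with $\gamma^i$, so $i=j$. Since the $P_i$ cover $B$, we conclude that $\mm(E_\delta(Y))\geq(1-C\delta)\mm(B)$.

Now let $Y_n$ be finite sets increasing to a dense subset of $B$. By the Arzel\`a--Ascoli theorem and the continuity of $\Phi$, a point belonging to infinitely many $E_\delta(Y_n)$ belongs to $E_\delta$. All these sets lie in $B'$, so $\mm(E_\delta)\geq\limsup_n\mm(E_\delta(Y_n))\geq(1-C\delta)\mm(B)$. The Bishop--Gromov inequality \cite{Sturm} gives $\mm(B')\leq(1+C\delta)\mm(B)$, and therefore
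\[
\mm(B\setminus E_\delta)\leq\mm(B')-\mm(E_\delta)\leq C\delta\,\mm(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point}]
Let $x\in B\cap E_\delta$. Then $x$ is the point at time $\delta$ of a geodesic from some $z\in B$ to a minimizer $\bar y$ of $\Phi(z,\cdot)$. Let $\ell\leq2R$ be the length of this geodesic.

\emph{Step 1: a small gap gives an almost geodesic.} For $y\in B$ put $v:=\sfd(x,y)/(1-\delta)\leq4R$ and $w:=\sfd(z,y)$, so that $w\leq\delta\ell+(1-\delta)v$. For $m>1$ define
\[
I_m:=\delta\ell^m+(1-\delta)v^m-w^m\geq0 .
\]
With $\kappa:=(1-\delta)^{p-1}/p$ we have
\[
\Phi(z,y)\geq\Phi(z,\bar y)=\kappa\delta\ell^p+c(x,\bar y)-\psi(\bar y)\geq\kappa\delta\ell^p+\varphi(x),
\]
and hence
\[
\kappa I_p=\kappa\delta\ell^p+c(x,y)-\psi(y)-\Phi(z,y)\leq G(x,y).
\]
If $p\geq2$, Jensen's inequality gives $I_p\geq(w^2+I_2)^{p/2}-w^p\geq I_2^{p/2}$. If $p<2$, put $\lambda:=\frac12p(p-1)(4R)^{p-2}$. The function $r\mapsto r^p-\lambda r^2$ is convex and non-decreasing on $[0,4R]$, which gives $I_p\geq\lambda I_2$. In both cases $I_2\leq CG(x,y)^q$.

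Consider the curve which follows the given geodesic from $z$ to $x$ on $[0,\delta]$, and any geodesic from $x$ to $y$, affinely reparametrized, on $[\delta,1]$. Its energy is $\frac12(\delta\ell^2+(1-\delta)v^2)=\frac12(w^2+I_2)$. It is thus an $(8R^2,CG(x,y)^q)$-geodesic.

\emph{Step 2: the estimates at $x$.} Let $y_0$ be any zero of $G(x,\cdot)$, let $y\in B$, and let $\gamma,\gamma'$ be geodesics from $x$ to $y_0$ and to $y$. Apply Proposition \ref{pro:qnb} at time $\delta+(1-\delta)t$ to the two curves given by Step 1. We get, with $C_1=C_1(K,N,p,R)$,
\begin{equation}\label{eq:atx}
\sfd(\gamma_t,\gamma'_t)\leq C_1(\delta(1-t))^{-40N}G(x,y)^{q/2}\qquad\text{for all }t\in[0,1).
\end{equation}
Both geodesics have length at most $2R$. Therefore, for every $s\in(0,1]$,
\[
\sfd(y_0,y)\leq4Rs+C_1(\delta s)^{-40N}G(x,y)^{q/2}.
\]
If $G(x,y)=0$, letting $s\downarrow0$ gives $y=y_0$, so the zero $T(x)$ is unique. Otherwise put $s:=\delta^{-1}G(x,y)^{q/(80N+2)}$. Using the last inequality if $s\leq1$, and $\sfd(y_0,y)\leq2R$ if $s>1$, we obtain
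\begin{equation}\label{eq:atx2}
\sfd(T(x),y)\leq(4R+C_1)\,\delta^{-1}G(x,y)^{\frac q{80N+2}} .
\end{equation}

\emph{Step 3: the function $g$.} Define
\[
g(x):=(1+4R+C_1)\inf\{2^j\ :\ j\geq1,\ x\in E_{2^{-j}}\},\qquad\text{with }\inf\emptyset=\infty .
\]
This is a Borel function, and \eqref{eq:end}, \eqref{eq:mid} follow from \eqref{eq:atx2}, \eqref{eq:atx}. The set $\{g>(1+4R+C_1)2^j\}$ is contained in $B\setminus E_{2^{-j}}$. Proposition \ref{pro:ext} then gives $\mm_B(\{g>\lambda\})\leq C/\lambda$ for every $\lambda>0$.
\end{proof}

\section{The exponent must depend on the dimension}\label{se:ex}

The space in Theorem \ref{thm:ex} is a weighted Grushin half-plane. Such spaces arise in the work of Pan--Wei \cite{PW}, and their $\RCD$ property is studied in \cite{RiSt,BT}. We recall the computation for the parameters we need. For $N\geq5$ put
\[
\alpha:=\frac{\sqrt{N-1}-1}2\geq\frac12,\qquad\qquad b:=\frac{N-2}2=2\alpha(\alpha+1).
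\]
Let $\X=[0,\infty)\times\R$ be the metric completion of $(0,\infty)\times\R$ with the metric $\d r^2+r^{-2\alpha}\d v^2$, and let $\mm:=r^b\,{\rm vol}=r^{b-\alpha}\,\d r\,\d v$. On $\{r>0\}$ the Bakry--\'Emery tensor ${\rm Ric}_N$ is diagonal, with eigenvalues
\[
\frac1{r^2}\Big(b-\alpha(\alpha+1)-\frac{b^2}{N-2}\Big)=0,\qquad\qquad\frac{\alpha(b-\alpha-1)}{r^2}\geq0 .
\]
For $r_0>0$ the set $\{r\geq r_0\}$ is geodesically convex, because replacing $r$ by $\max\{r,r_0\}$ shortens every curve that leaves it and comes back. A closed geodesically convex domain with ${\rm Ric}_N\geq0$ is an $\RCD(0,N)$ space, see \cite{Han}. Letting $r_0\downarrow0$ and using the stability of the $\RCD$ condition \cite{EKS,GMS}, we see that $(\X,\sfd,\mm)$ is $\RCD(0,N)$.

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Let $\rho$ be the Lebesgue measure on $S:=[1,2]\times[0,1]$. For a large even integer $n$ put $\ell:=1/n$ and, for $j=1,\dots,n$,
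\[
S_j:=[1,2]\times[(j-1)\ell,j\ell],\qquad v_j:=(j-\tfrac12)\ell,\qquad y_j:=(0,v_j).
\]
For $\kappa\in(0,1/4]$ to be chosen, let $y_j':=(\kappa,v_j)$ if $j$ is odd and $y'_j:=y_j$ if $j$ is even. Let $\mu_n$ and $\nu_n$ be the uniform measures on $\{y_j\}$ and $\{y'_j\}$. Then $0<W_\infty(\mu_n,\nu_n)\leq\kappa$.

Translations and reflections in $v$ are isometries, and $(r,v)\mapsto(r,\lambda v)$ is $1$-Lipschitz for $\lambda\in[0,1]$. Hence $\sfd((r,v),(0,v'))$ is a non-decreasing function of $|v-v'|$. The map equal to $y_j$ on $S_j$ thus sends each point to a nearest atom of $\mu_n$, and so it is $T_{\mu_n}$.

Let $x=(r,v)\in S$ and $y=(r',v')$ with $r'\leq1/4$. Joining $x$ to $y$ by two straight segments through $(1/2,v')$, we get
\[
r-r'\leq\sfd(x,y)\leq r-r'+4^\alpha|v-v'|^2 .
\]
So there is $C_\alpha>0$, depending only on $\alpha$, such that
\begin{equation}\label{eq:cost}
0\leq c(x,y)-\tfrac12(r-r')^2\leq C_\alpha\ell^2\qquad\text{whenever }|v-v'|\leq2\ell .
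\end{equation}
Choose $\kappa:=7C_\alpha\ell^2$. Let $j$ be odd, $x=(r,v)\in S_j\cap\{r\leq4/3\}$ and $\bar x=(\bar r,\bar v)\in S_{j+1}\cap\{r\geq5/3\}$. By \eqref{eq:cost},
\[
c(x,y'_j)+c(\bar x,y'_{j+1})-c(x,y'_{j+1})-c(\bar x,y'_j)\geq\kappa(\bar r-r)-2C_\alpha\ell^2>0 .
\]
By cyclical monotonicity, $(x,y_j')$ and $(\bar x,y'_{j+1})$ cannot both lie in the support of the optimal plan from $\rho$ to $\nu_n$. Hence on almost all of at least one of these two rectangles, each of mass $\ell/3$, the maps $T_{\mu_n}$ and $T_{\nu_n}$ select atoms with different indices. Summing over odd $j$, this happens on a set of $\rho$-measure at least $1/6$.

A curve of length $\lambda$ starting on $\{r=0\}$ stays in $\{r\leq\lambda\}$, so it changes $v$ by at most $\lambda^{1+\alpha}$. Thus for $i\neq j$ and $n$ large
\[
\sfd(y_i,y'_j)\geq\ell^{1/(1+\alpha)}-\kappa\geq\tfrac12\ell^{1/(1+\alpha)} .
\]
It follows that
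\[
\int\sfd(T_{\mu_n},T_{\nu_n})\,\d\rho\geq\frac1{12}\,\ell^{1/(1+\alpha)}=c_0\,\kappa^{1/(2+2\alpha)}
\]
with $c_0>0$ independent of $n$. Since $2+2\alpha=1+\sqrt{N-1}$, the proof is complete.
\end{proof}

The same construction works for $\alpha=0$, in the Euclidean half-plane with the Lebesgue measure. There it gives $|T^t_{\mu_n}-T^t_{\nu_n}|\geq t\ell/2$ on a set of mass at least $1/6$, while $W_1(\mu_n,\nu_n)\leq7C_0\ell^2$. This proves that for $p=2$ the power $1/2$ in \eqref{eq:interior} cannot be improved.

\end{document}
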